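\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\R}{\mathsf{R}}

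\begin{document}

\title{The Tate conjecture for all powers of cyclic covers\\ of large prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zarhin studied the Tate classes on powers of the Jacobians of the curves $z^n=P(x)$. We consider the covers $z^n=P(x_1,\dots,x_m)$ for $m\geq2$, whose cohomology does not come from abelian varieties in general. Let $P$ be any polynomial over a number field satisfying an explicit Zariski open condition. For all large primes $n$ and all $\ell$, we show that the $\ell$-adic monodromy group is as large as the deck transformations and Poincar\'e duality allow. We deduce the Tate and semisimplicity conjectures for all powers, and all products, of smooth projective models of these covers. This is unconditional if $m=2$, and in every dimension if the leading form of $P$ is a Fermat form of prime degree. In general, it holds as soon as it holds for the powers of the hypersurface defined by the leading form.
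\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $k\subset\Qb$ be a number field and $P\in k[x_1,\dots,x_m]$ a polynomial of degree $d$. For each $n\geq1$, the equation
\begin{equation}\label{eq:cover}
z^n=P(x_1,\dots,x_m)
\end{equation}
defines a cyclic cover of the affine space. Its cohomology splits into eigenspaces $V_\chi$ indexed by the characters $\chi$ of $\mu_n$, and the traces of Frobenius on $V_\chi$ are multiplicative character sums over the values of $P$.

We say that a smooth projective variety $Y$ over $k$ \emph{satisfies the Tate conjecture} \cite{Tate} for a prime $\ell$ if the Galois representation $\HH^*(Y_{\Qb},\Qb_\ell)$ is semisimple and if, for each $j$, the classes in $\HH^{2j}(Y_{\Qb},\Qb_\ell(j))$ fixed by an open subgroup are linear combinations of classes of algebraic cycles. For varieties prescribed in advance, the main known cases rest on a relation with abelian varieties, as in the work of Faltings \cite{Faltings83}, of Shioda on Fermat varieties \cite{Shioda}, and of Moonen on varieties with $h^{2,0}=1$ \cite{Moonen}. When $m=1$, Zarhin studied the endomorphisms of the Jacobian of \eqref{eq:cover}, and the Tate classes on its powers, assuming that $P$ has a large Galois group \cite{Zarhin}.

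For $m\geq2$, one can fix $n$ and let $P$ vary. Hilbert's irreducibility theorem then transfers the geometric monodromy to the members outside a thin set, as in \cite{Terasoma}. This set depends on $n$, and the method says nothing about a given polynomial. One can also fix $P$ and let $\chi$ vary. Over a finite field, Katz showed that the Frobenius classes on $V_\chi$ are then governed by a Tannakian group for multiplicative convolution \cite{Katz}. In characteristic zero, the analogous question for divisors on elliptic surfaces is the boundedness of the Mordell--Weil rank over $\C(t^{1/n})$. It was raised by Silverman \cite{Silverman} and has been answered in the recent preprint \cite{MW}. In this article, we fix $P$ and determine the Tate classes of all codimensions on all powers of the covers \eqref{eq:cover}.

\subsection{Main theorem}
Throughout, $m\geq2$, $d\geq3$ and $r=(d-1)^m$. We denote by $P_d$ the leading form of $P$ and by $Z\subset\PP^{m-1}$ its zero locus.

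\begin{defn}
The polynomial $P$ is \emph{admissible} if $Z$ is smooth, $P$ has $r$ non-degenerate critical points, the critical values $c_1,\dots,c_r$ are nonzero, and the ratios $c_i/c_j$ for $i\neq j$ are pairwise distinct.
\end{defn}

This is a Zariski open condition. Any smooth form $P_d$ is the leading form of an admissible polynomial: adding a general linear form makes the critical points non-degenerate with distinct values, and then all but finitely many constant terms work. For instance, $x^3-3x+y^3-12y+1$ is admissible, with critical values $-17,-13,15,19$.

For a prime $n\nmid d$, let $Y_n$ be the smooth projective model of \eqref{eq:cover} described in Section~\ref{sec:etale}.

\begin{thm}\label{thm:tate}
Let $P$ be admissible. There exists $n_0$ with the following property. Let $Y=Y_{n_1}\times\dots\times Y_{n_t}$, where the $n_i\geq n_0$ are primes, not necessarily distinct, and let $\ell$ be any prime.
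\begin{enumerate}
\item If $m=2$, or if $d$ is prime and $P_d=x_1^d+\dots+x_m^d$, then $Y$ satisfies the Tate conjecture for $\ell$.
\item In general, $Y$ satisfies the Tate conjecture for $\ell$ if all powers of $Z$ do.
\end{enumerate}
\end{thm}

We deduce this from a computation of the \emph{connected monodromy group}, that is, the identity component of the Zariski closure of the image of Galois. For $\chi\neq1$, the space $V_\chi$ has dimension $r$, and $V_{\chi^{-1}}\simeq V_\chi^\vee(-m)$. Let $\Phi_n$ be a set of representatives for the nontrivial characters of $\mu_n$ up to inversion.

\begin{thm}\label{thm:mono}
Let $P$ be admissible and let $T$ be a smooth projective variety over $k$. There exists $n_0$ with the following property. Let $\mathcal N$ be a finite set of primes $n\geq n_0$ and $\ell$ any prime. Let $G_W$ be the connected monodromy group of $W=\HH^*(T_{\Qb},\Qb_\ell)\oplus\Qb_\ell(1)$. Then the connected monodromy group of $W\oplus\bigoplus_{n\in\mathcal N}\bigoplus_{\chi\in\Phi_n}V_\chi$ is
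\[
G_W\times\prod_{n\in\mathcal N}\prod_{\chi\in\Phi_n}\GL(V_\chi).
\]
\end{thm}

\begin{rek}
If $d\geq2m+1$, formula \eqref{eq:hodge} with $e=m+1$ shows that $V_\chi$ has Hodge numbers $h^{m,0}\neq0$ and $h^{0,m}\neq0$ at some embedding. The Hodge--Tate cocharacter then has the weight $m\geq2$ on the Lie algebra of $\GL(V_\chi)$. So $V_\chi$ does not lie in the tensor category generated by abelian varieties.
\end{rek}

\begin{rek}
The bound $n_0$ depends on $P$, and we do not compute it. The proof concerns Galois representations only. It gives neither the Hodge conjecture nor the Mumford--Tate conjecture for $Y_n$.
\end{rek}

\subsection{Sketch of the proof}
\begin{itemize}
\item The de Rham counterparts of the $V_\chi$ are the twisted cohomologies $H(s)$ of $P^s$, for $s=b/n$. They are specializations of a single difference module $M$ over $k(s)$, the Mellin transform of the Gauss--Manin system \cite{LS}. We show that its difference Galois group contains $\SL_r$. The condition on the ratios $c_i/c_j$ is the multiplicative form of a condition used for differential equations in \cite{BBH}. Conditions of this Sidon type also appear in \cite{FFK}.

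\item We fix an auxiliary prime $p$. A Galois stable line in a tensor construction on $V_\chi$ gives a sequence of lines, linked by the crystalline Frobenius, at the fractional parts of $s,ps,p^2s,\dots$. Purity forces these lines, or their complex conjugate counterparts, to lie in $F^0$. This use of purity goes back to Faltings \cite{Faltings83}. Long Frobenius orbits are exploited by Lawrence--Venkatesh \cite{LV} and, for torsion characters, by Lawrence--Sawin \cite{LSaw}.

\item The Frobenius depends continuously on $s$ in the $p$-adic topology, which is a weak form of Dwork's Boyarsky principle \cite{Dwork}. The conditions imposed by $F^0$ depend instead on the digits of the real number $s$ in base $p$. We construct a finite word of digits for which these conditions are contradictory. For large $n$, the $p$-adic position and the first digits of $b/n$ can be prescribed independently by Galois conjugation. Prescribing digits in this way is in the spirit of Ferrero--Washington \cite{FW}.

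\item It follows that each $V_\chi$ has monodromy $\GL_r$. Finally, the Hodge numbers of $H(s)$ vary with $s$ enough to exclude every relation between different $V_\chi$, including relations between their determinants. So there are no exotic Tate classes on any power.
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:covers} describes the cohomology of the covers. We study the difference module in Section~\ref{sec:mellin} and the Frobenius structures in Section~\ref{sec:frob}. Theorems~\ref{thm:mono} and~\ref{thm:tate} are proved in Section~\ref{sec:mono}.

\section{Properties of the cyclic covers}\label{sec:covers}
From now on, $P$ is admissible. This section collects what we need about the \'etale cohomology and the Hodge numbers of the covers.

\subsection{The \'etale cohomology}\label{sec:etale}
Let $D_0\subset\PP^m$ be the closure of $\{P=0\}$ and $D_\infty$ the hyperplane at infinity. These divisors are smooth and meet transversally along $Z$. We put $D=D_0+D_\infty$ and $U=\PP^m\setminus D$. The section $\dd P/P$ of $\Omega^1_{\PP^m}(\log D)$ has residues $1$ and $-d$, so its zeros are the $r$ critical points of $P$. Hence the Euler characteristic of $U$ is $(-1)^mr$.

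Let $n\nmid d$ be a prime, $U_n\to U$ the \'etale cover \eqref{eq:cover}, and $X_n$ the normalization of $\PP^m$ in $U_n$. The map $X_n\to\PP^m$ is totally ramified along $D$. The variety $X_n$ is smooth away from $Z$, and along $Z$ it has a transversal cyclic quotient surface singularity. We define $Y_n$ as the transversal minimal (Hirzebruch--Jung) resolution. It carries an action of $\mu_n$, and its exceptional locus is a chain of $\PP^1$-bundles $E_1,\dots,E_\kappa$ over $Z$.

For a nontrivial character $\chi\colon\mu_n(\Qb)\to\Qb_\ell^\times$, let $V_\chi$ be the $\chi$-eigenspace of $\HH^m(U_{n,\Qb},\Qb_\ell)$. It is a representation of $\Gal(\Qb/k(\mu_n))$. The corresponding rank one local system on $U$ has nontrivial monodromy around both components of $D$. So its cohomologies with and without compact support agree, and they are concentrated in degree $m$ because $U$ is affine. Therefore $\dim V_\chi=r$, and
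\begin{equation}\label{eq:decomp}
\HH^*(Y_n)=\HH^*(\PP^m)\oplus\bigoplus_{i=1}^{\kappa}\HH^{*-2}(Z)(-1)\oplus\bigoplus_{\chi\neq1}V_\chi .
\end{equation}
The middle summands are embedded by the correspondences $Z\leftarrow E_i\to Y_n$, and $\mu_n$ acts trivially on them. In particular, $V_\chi$ is the whole $\chi$-eigenspace of $\HH^*(Y_n)$. It is pure of weight $m$, and $V_{\chi^{-1}}\simeq V_\chi^\vee(-m)$. By the trace formula, the $V_\chi$ form compatible systems as $\ell$ varies.

\subsection{The Hodge filtration}
For $s$ in a field containing $k$, we put $\nabla_s=\dd+s\,\dd P/P$ and
\[
H(s)=\Omega^m(U)/\nabla_s\Omega^{m-1}(U).
\]
Multiplication by $P$ induces an isomorphism $\tau\colon H(s)\to H(s-1)$. For $e\in\Z$, consider the complex
\[
C_e(s)=\bigl(\Omega^\bullet_{\PP^m}(\log D)(-eD_\infty),\nabla_s\bigr),
\]
whose residues are $s$ and $e-ds$. If $ds\notin\Z$, its hypercohomology is $H(s)$, placed in degree $m$, and $\dim H(s)=r$ \cite[\S2]{EV}. The stupid filtration of $C_e(s)$ then induces a filtration $F_e^\bullet$ on $H(s)$.

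Let $s=b/n$ with $n\nmid b$. The map $\omega\mapsto z^b\omega$ identifies $H(s)$ with the subspace of $\HH^m_{\dR}(U_n)$ on which $\zeta\in\mu_n$ acts by $\zeta^b$. The identifications for $s$ and $s-1$ differ by $\tau$. If $0<s<1$, the Hodge filtration is $F_e^\bullet$ for $e=\lceil ds\rceil$, and the Hodge spectral sequence degenerates \cite[\S3]{EV}. So the graded pieces have dimensions
\begin{equation}\label{eq:hodge}
h^q(e)=\dim\HH^{m-q}\bigl(\PP^m,\Omega^q(\log D)(-e)\bigr)=(-1)^{m-q}\chi\bigl(\Omega^q(\log D)(-e)\bigr).
\end{equation}
These numbers do not change if we replace $P$ by a Galois conjugate. For $1\leq e\leq d$, we put $w(e)=\sum_qq\,h^q(e)$.

\begin{lem}\label{lem:w}
Let $\theta=(r-(-1)^m)/d$.
\begin{enumerate}
\item We have $w(e)=w(1)-(e-1)\theta$, and $w(1),\dots,w(d)$ are distinct modulo $r$.
\item There exists $e\in\{1,\dots,d\}$ such that each of $F_e^\bullet$ and $F_{d+1-e}^\bullet$ has at least two nonzero graded pieces.
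\end{enumerate}
\end{lem}
\begin{proof}
The restriction of $\Omega^q(\log D)$ to $D_\infty$ is an extension of $\Omega^{q-1}_{D_\infty}(\log Z)$ by $\Omega^q_{D_\infty}(\log Z)$. Hence
\[
w(e)-w(e+1)=\sum_q(-1)^{m-q}q\,\chi\bigl(\Omega^q(\log D)(-e)|_{D_\infty}\bigr)
=(-1)^{m+1}\sum_q(-1)^q\chi\bigl(\Omega^q_{D_\infty}(\log Z)(-e)\bigr).
\]
By Riemann--Roch, the last sum is the topological Euler characteristic of $D_\infty\setminus Z$. The Milnor fibre $\{P_d=1\}$ is an \'etale cover of degree $d$ of this variety, and it has Euler characteristic $1+(-1)^{m-1}r$. So $w(e)-w(e+1)=\theta$. Since $r>d-1$, we have $0<(d-1)\theta<r$, which proves the first statement.

If $F_e^\bullet$ has a single nonzero graded piece, then $r\mid w(e)$. This happens for at most one $e$. As $d\geq3$, the sets $\{1,d\}$ and $\{2,d-1\}$ are disjoint, so one of them avoids this value.
\end{proof}

\section{The difference module}\label{sec:mellin}
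In this section, $s$ is an indeterminate and $M=H(s)$. This is a vector space of dimension $r$ over $k(s)$, with the semilinear bijection
\[
\tau\bigl(a(s)\,\omega\bigr)=a(s+1)\,P\omega .
\]
We determine the Galois group of this difference module up to scalars.

\subsection{Specialization}\label{sec:special}
For large $j$, the terms of $C_{-j}(s)$ have no higher cohomology. So $M$ is the cokernel of the map
\begin{equation}\label{eq:present}
\nabla_s\colon\Gamma\bigl(\Omega^{m-1}(\log D)(jD_\infty)\bigr)\otimes k(s)\longrightarrow\Gamma\bigl(\Omega^m(\log D)(jD_\infty)\bigr)\otimes k(s),
\end{equation}
and the same presentation holds for each value of $s$ with $ds\notin\Z$. We fix forms $\omega_1,\dots,\omega_r$ in $\Gamma(\Omega^m(\log D)(jD_\infty))$ that give a basis of $M$. By generic base change, for all but finitely many values of $s$ with $ds\notin\Z$, they give a basis of $H(s)$, and the map $\tau$ and the filtrations $F_1^\bullet,\dots,F_d^\bullet$ on $H(s)$ are the specializations of those on $M$.

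In the rest of this section, we extend the constants from $k$ to $\C$ by an arbitrary embedding.

\subsection{The local structure at $\infty$}
\begin{lem}\label{lem:formal}
We have $M\otimes\C((1/s))=M_1\oplus\dots\oplus M_r$, where $M_i$ has a basis $v_i$ with $\tau v_i=c_i(1+O(1/s))v_i$.
\end{lem}
\begin{proof}
Let $A$ be the local ring of $\C(s)$ at $s=\infty$. For large $j$, let $L_j$ be the cokernel of $s^{-1}\nabla_s$ in \eqref{eq:present}, taken with coefficients in $A$. Modulo $1/s$, the complex $C_{-j}(s)$ with differential $s^{-1}\nabla_s$ is the Koszul complex of $\dd P/P$. So $L_j/s^{-1}L_j$ is the space of sections of $\Omega^m$ over the $r$ critical points. By Nakayama's lemma, $L_j$ is a lattice in $M$ that does not depend on $j$. Since $\tau L_j\subset L_{j+d}$, this lattice is stable under $\tau$, and $\tau$ acts on its reduction as multiplication by $P$. The eigenvalues $c_i$ of this action are distinct and nonzero. So the off-diagonal terms of $\tau$ can be removed order by order in $1/s$.
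\end{proof}

For a rank one module over $\C((1/s))$ given by $\tau v=c(1+O(1/s))v$, the constant $c$ does not depend on the basis $v$. We call it the \emph{leading constant}.

\subsection{Irreducibility}
\begin{lem}\label{lem:simple}
The difference module $M$ is simple.
\end{lem}
\begin{proof}
The module $\mathcal M=\Omega^m(U)[s]/\nabla_s\Omega^{m-1}(U)[s]$ over $\C[s]\langle\tau^{\pm1}\rangle\simeq\mathcal D(\Gm)$ is the Gauss--Manin system of $P\colon U\to\Gm$ in top degree \cite{LS}, and $M=\C(s)\otimes_{\C[s]}\mathcal M$. The constant module $\mathcal O_{\Gm}$ is torsion over $\C[s]$. By the Riemann--Hilbert correspondence, it is therefore enough to show that the perverse sheaf $\mathcal P={}^p\mathcal H^0(\mathrm RP_*\C[m])$ on $\mathbb A^1$ has only one non-constant composition factor.

Since $Z$ is smooth, $P$ is tame and has no vanishing cycles at infinity \cite{Broughton}. So $\mathcal P$ has one-dimensional spaces of vanishing cycles $\phi_i$ at the points $c_i$, and no others. Choose a distinguished system of paths from the $c_i$ to a regular value. For $i\neq j$, the variation map followed by the canonical map gives a map $\phi_i\to\phi_j$. Up to sign, it is the intersection number of the two vanishing cycles. For small $\varepsilon$, the polynomial $\varepsilon^dP(x/\varepsilon)$ is a morsification of the isolated singularity $P_d$. So these numbers form a Dynkin diagram of $P_d$, which is connected by a theorem of Gabrielov and Lazzeri \cite[\S3.2]{AGV}.

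For a subobject $\mathcal P'\subset\mathcal P$, let $I$ be the set of $i$ such that $\mathcal P'$ has nonzero vanishing cycles at $c_i$. By functoriality, the map $\phi_i\to\phi_j$ is zero for $i\in I$ and $j\notin I$. Thus $I$ is empty or contains all indices. So $\mathcal P'$ or $\mathcal P/\mathcal P'$ has no vanishing cycles, and is constant.
\end{proof}

\subsection{The difference Galois group}
Difference modules over $\C(s)$ form a neutral Tannakian category over $\C$. Let $G\subset\GL_r$ be the Galois group of $M$. Its group of components $G/G^\circ$ is cyclic \cite[Ch.\,1]{vdPS}.

\begin{prop}\label{prop:galois}
The group $G$ contains $\SL_r$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:simple}, $G$ acts irreducibly on $\C^r$, so $G^\circ$ acts semisimply. Suppose that $G^\circ$ acts reducibly. Then the representation $\End_{G^\circ}(\C^r)$ of $G/G^\circ$ contains a nontrivial character. Hence $M\simeq M\otimes N$, for a nontrivial rank one module $N$ of finite order. Write $N$ as $\tau v=a(s)v$. As $N$ has finite order, the divisor of $a$ has degree zero on each coset of $\Z$ in $\C$. After a change of basis, $a$ is therefore a constant $\zeta\neq1$. By Lemma~\ref{lem:formal}, multiplication by $\zeta$ permutes the $c_i$. Then $r\geq2$ of the ratios $c_i/c_j$ are equal to $\zeta$, a contradiction. So $G^\circ$ acts irreducibly.

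The Lie algebra of $G$ corresponds to a difference submodule $\mathfrak G\subset\End(M)$. It is a Lie subalgebra, and it generates $\End(M)$ as an associative algebra by Burnside's theorem. Over $\C((1/s))$, the modules $\Hom(M_j,M_i)$ for $i\neq j$ have pairwise distinct leading constants, all different from $1$. So $\mathfrak G\otimes\C((1/s))$ is the sum of a space of diagonal matrices and of the lines $\Hom(M_j,M_i)$, for $(i,j)$ in some set $\Sigma$. Since $\mathfrak G$ generates the matrix algebra, the directed graph $\Sigma$ is strongly connected. Taking brackets along simple paths, we see that $\Sigma$ contains all pairs with $i\neq j$. Hence $\mathfrak G\supset\mathfrak{sl}(M)$.
\end{proof}

For a representation $\R$ of $\PGL_r$ and a vector space $V$ of dimension $r$, we write $\R(V)$ for the associated tensor construction.

\begin{cor}\label{cor:span}
Let $\R$ be an irreducible representation of $\PGL_r$, let $\lambda$ be a nonzero linear form on $\R(M)$, and let $q\geq1$. For all but finitely many values of $s$ with $ds\notin\Z$, the linear forms
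\[
\lambda(s-qi)\circ\tau^{qi},\qquad0\leq i<\dim\R,
\]
are a basis of the dual of $\R(H(s))$.
\end{cor}
\begin{proof}
Put $E=\R(M)$. It suffices to show that $E$, and hence its dual, is simple for $\tau^q$. Let $B$ be the difference module with basis $(v_i)_{i\in\Z/q}$ and $\tau v_i=v_{i+1}$. It is a sum of $q$ distinct rank one modules of finite order. Since $G^\circ$ acts irreducibly on $\R$, the corresponding summands of $E\otimes B$ are simple and pairwise non-isomorphic. So every submodule of $E\otimes B$ has the form $E\otimes B'$. If $E'\subset E$ is stable under $\tau^q$, then $\bigoplus_i\tau^iE'\otimes v_i$ is such a submodule. This forces $E'=0$ or $E'=E$.
\end{proof}

\section{Frobenius structures}\label{sec:frob}
The goal of this section is Proposition~\ref{prop:noline}, which excludes Galois stable lines at one well chosen prime $p$. Our theorems are insensitive to finite extensions of $k$, so we assume that $k$ is Galois over $\Q$.

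\subsection{The auxiliary prime}\label{sec:choices}
We make the following choices, none of which depends on $n$.
\begin{itemize}
\item Let $\mathcal R$ be the finite set of nontrivial irreducible representations of $\PGL_r$ that occur in the exterior algebra of $\mathfrak{sl}_r$, and let $\nu$ be the largest of their dimensions.
\item By van der Waerden's theorem \cite{vdW}, we choose $L$ such that, whenever $L$ consecutive integers are covered by two sets, one of these contains an arithmetic progression of length $\nu$.
\item We choose $e$ as in the second part of Lemma~\ref{lem:w}, and put $e'=d+1-e$.
\item We choose a prime $p>d(L+2)$ that splits completely in $k$, such that at each place above $p$ the polynomial $P$ is integral and $D$ reduces to a divisor with simple normal crossings.
\item We choose a set $J$ of $L$ consecutive integers $\delta$ such that $[\frac\delta p,\frac{\delta+1}p]\subset(\frac{e-1}d,\frac ed)$.
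\item We choose an embedding $\iota\colon k\to\Q_p$ and a complex conjugation $c\in\Gal(\Qb/\Q)$.
\end{itemize}
In this section, $H(s)$ and $H'(s)$ denote the spaces attached to $\iota(P)$ and $\iota c(P)$, with coefficients in $\Qb_p$, and $M$ and $M'$ denote the corresponding difference modules. The results of Section~\ref{sec:mellin} apply to them through an isomorphism $\Qb_p\simeq\C$.

Let $\R\in\mathcal R$. The filtration $F_e^\bullet$ is split by a cocharacter that is nontrivial in $\PGL_r$. Its weights on $\R$ are not all zero, and their sum is zero. So $F_e^0\R(M)\neq\R(M)$, and we choose a nonzero linear form $\lambda$ on $\R(M)$ that vanishes on $F_e^0$. In the same way, we choose a nonzero form $\lambda'$ on $\R(M')$ that vanishes on $F_{e'}^0$.

Let $S\subset\Z_p$ be the set of rational numbers whose denominator is a prime larger than some bound. We take this bound larger than $p$, and so large that $S$ avoids the following finite sets: the exceptional values of Section~\ref{sec:special}, the poles of the forms $\lambda$ and $\lambda'$, and the exceptional values of Corollary~\ref{cor:span} for these forms and $q\leq L$. The set $S$ is stable under $s\mapsto ps$, under $s\mapsto-s$ and under integer translations.

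\subsection{Continuity of Frobenius}
Let $s=b/n\in S$. The construction of $Y_n$ works over $\Z_p$, where it gives a smooth projective compactification of $U_n$ with normal crossings boundary. The crystalline Frobenius $\varphi$ of $\HH^m_{\dR}(U_n/\Q_p)$ is bijective. It is induced by the overconvergent lift
\[
x_i\mapsto x_i^p,\qquad z\mapsto z^p\bigl(P(x^p)/P(x)^p\bigr)^{1/n}.
\]
So it restricts to an isomorphism $\varphi_s\colon H(s)\to H(ps)$.

\begin{lem}\label{lem:cont}
The matrix of $\varphi_s$ in the bases $\omega_1,\dots,\omega_r$ is a $p$-adically continuous function of $s\in S$. The same holds for $H'$.
\end{lem}
\begin{proof}
Put $A_j=\Gamma(\PP^m_{\Z_p},\Omega^m(\log D)(jD_\infty))$. We fix $j$ so large that the terms of $C_{-j}$ and $C_{-pj}$ have no higher cohomology over $\Z_p$, and that the $\omega_i$ lie in $A_j[1/p]$.

The module $(\mathcal O(jD_\infty),\nabla_s)$ defines a logarithmic crystal on $(\PP^m,D)$ \cite{Kato}. Its pullback by Frobenius is isomorphic to $(\mathcal O(pjD_\infty),\nabla_{ps})$. For a local logarithmic lift $\Psi$ of Frobenius, the isomorphism is multiplication by $(\Psi^*P/P^p)^s$, where $\Psi^*P/P^p\in1+p\mathcal O$. On cohomology in degree $m$, we obtain a map
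\begin{equation}\label{eq:intfrob}
A_j/\operatorname{im}\nabla_s\longrightarrow A_{pj}/\operatorname{im}\nabla_{ps}.
\end{equation}
After inverting $p$, this map is $\varphi_s$, by the compatibility of logarithmic crystalline cohomology with the rigid cohomology of $U$ \cite{Shiho}.

Modulo $p^a$, the two crystals and the isomorphism between them depend only on $s$ modulo $p^a$. Since the cohomology in degree $m$ is a cokernel, it commutes with this reduction. So \eqref{eq:intfrob} modulo $p^a$ depends only on $s$ modulo $p^a$. Thus, if $\omega\in A_j$ and $s\equiv t\bmod p^a$, the classes $\varphi_s(\omega)$ and $\varphi_t(\omega)$ have representatives in $A_{pj}$ that are congruent modulo $p^a$. Finally, the matrix of the projection $A_{pj}\to H(ps)$ consists of rational functions of $s$ without poles in $S$. The lemma follows.
\end{proof}

\subsection{Construction of a word of digits}
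For $0<b<n$, let $s_i=\{p^ib/n\}$ be the fractional part of $p^ib/n$, and let $\delta_i=\lfloor ps_i\rfloor$ be the digits of $b/n$ in base $p$. Then
\[
s_{i+1}=ps_i-\delta_i,\qquad 1-s_{i+1}=p(1-s_i)-(p-1-\delta_i).
\]
So the Frobenius $\varphi$ of $\HH^m_{\dR}(U_n)$ is given by the maps
\begin{equation}\label{eq:transport}
\tau^{\delta_i}\varphi_{s_i}\colon H(s_i)\to H(s_{i+1}),\qquad
\tau^{p-1-\delta_i}\varphi_{1-s_i}\colon H'(1-s_i)\to H'(1-s_{i+1}).
\end{equation}
We equip these spaces with their Hodge filtrations $F^\bullet$.

\begin{prop}\label{prop:word}
Let $\R\in\mathcal R$. For every large prime $n$, there exists $0<b<n$ with the following property. For any lines $\Lambda\subset\R(H(s_0))$ and $\Lambda'\subset\R(H'(1-s_0))$, there is an $i\geq1$ such that
\[
\varphi^i\Lambda\not\subset F^0\R(H(s_i))\quad\text{and}\quad\varphi^i\Lambda'\not\subset F^0\R(H'(1-s_i)).
\]
\end{prop}
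\begin{proof}
For any $t\in S$ and any word $\underline\delta=(\delta_0,\dots,\delta_{N-1})$ with letters in $J$, put $t_0=t$ and $t_{i+1}=pt_i-\delta_i$. Vectors $v\in\R(H(t))$ and $v'\in\R(H'(1-t))$ have images $v_i\in\R(H(t_i))$ and $v_i'\in\R(H'(1-t_i))$ under the maps \eqref{eq:transport}, written with $t_i$ in place of $s_i$. Let $C(t,\underline\delta)$ be the Zariski closed set of pairs of lines $([v],[v'])$ such that
\begin{equation}\label{eq:bilinear}
\lambda(t_i)(v_i)\cdot\lambda'(1-t_i)(v_i')=0\qquad\text{for }1\leq i\leq N.
\end{equation}

\noindent\textbf{Step 1.} We fix $t\in S$ and find a word for which $C(t,\underline\delta)$ is empty. Suppose that $C(t,\underline\delta)$ contains a point $([v],[v'])$. The vectors $u=\varphi_{t_N}v_N$ and $u'=\varphi_{1-t_N}v_N'$ are nonzero. Consider the sets
\[
\{\delta\in J\mid\lambda(pt_N-\delta)(\tau^\delta u)=0\}\quad\text{and}\quad
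\{\delta\in J\mid\lambda'(1-pt_N+\delta)(\tau^{p-1-\delta}u')=0\}.
\]
By Corollary~\ref{cor:span}, neither contains an arithmetic progression of length $\nu$. By the choice of $L$, some $\delta_N\in J$ lies outside both sets. Appending $\delta_N$ to the word removes the point $([v],[v'])$. Starting from the empty word, we obtain a strictly decreasing sequence of closed subsets of a product of two projective spaces. It must end with the empty set. We fix the resulting word $\underline\delta$, of length $N$.

\medskip
\noindent\textbf{Step 2.} In the bases derived from the $\omega_i$, the equations \eqref{eq:bilinear} are $N$ bilinear forms. Their coefficients depend continuously on $t\in S$, by Lemma~\ref{lem:cont} and because $\tau$, $\lambda$ and $\lambda'$ are given by rational functions. Having no common zero in the product of projective spaces is a Zariski open condition on these coefficients. So there exists $a$ such that $C(s,\underline\delta)$ is empty for all $s\in S$ with $s\equiv t\bmod p^a$.

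\medskip
\noindent\textbf{Step 3.} Choose one more letter $\delta_N\in J$. The real numbers $b$ such that $b/n\in(0,1)$ has first digits $\delta_0,\dots,\delta_N$ fill an interval of length $n/p^{N+1}$. If $n>p^{N+a+2}$, this interval contains an integer $b\equiv nt\bmod p^a$. For large $n$, we have $s_0=b/n\in S$, and $C(s_0,\underline\delta)$ is empty. For $i\leq N$, the condition $\delta_i\in J$ gives $\lceil ds_i\rceil=e$ and $\lceil d(1-s_i)\rceil=e'$. So $\lambda(s_i)$ and $\lambda'(1-s_i)$ vanish on $F^0$. An index $i$ at which \eqref{eq:bilinear} fails for $(\Lambda,\Lambda')$ has the required property.
\end{proof}

\subsection{Galois stable lines}\label{sec:lines}
Let $\ell$ be a prime and $V$ a $\Qb_\ell$-representation of an open subgroup of $\Gal(\Qb/k)$ that is de Rham above $\ell$. Each embedding $\sigma\colon\Qb\to\Qb_\ell$ singles out a place above $\ell$ and a component $\mathrm D_\sigma(V)$ of Fontaine's de Rham module at that place. The functor $\mathrm D_\sigma$ is a strictly exact tensor functor to filtered $\Qb_\ell$-vector spaces, and it is unchanged by restriction to open subgroups. Define $0<b_\sigma<n$ by $\chi=\sigma^{b_\sigma}$ on $\mu_n(\Qb)$. By the comparison theorem \cite{Faltings89} for $Y_n$, we have
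\begin{equation}\label{eq:compar}
\mathrm D_\sigma(V_\chi)=H(b_\sigma/n)\quad\text{for the polynomial }\sigma(P),
\end{equation}
with its Hodge filtration.

\begin{prop}\label{prop:noline}
Let $\ell=p$ and let $n$ be a large prime. For $\chi\neq1$ and $\R\in\mathcal R$, no line in $\R(V_\chi)$ is stable under an open subgroup of $\Gal(\Qb/k(\mu_n))$.
\end{prop}
\begin{proof}
Let $\Lambda$ be such a line. For each $\sigma$, we get a line $\Lambda_\sigma=\mathrm D_\sigma(\Lambda)$ in $\R(\mathrm D_\sigma(V_\chi))$. Let $q_\sigma$ be the largest integer $q$ with $\Lambda_\sigma\subset F^q$. The character $\Lambda$ is de Rham, so it comes from an algebraic Hecke character, whose infinity type is given by the $q_\sigma$ \cite[Ch.\,III]{Serre}. It has weight $0$, because scalars act trivially on $\R$. Hence $q_\sigma+q_{\sigma c}=0$, and
\begin{equation}\label{eq:either}
\Lambda_\sigma\subset F^0\quad\text{or}\quad\Lambda_{\sigma c}\subset F^0\qquad\text{for every }\sigma.
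\end{equation}

Let $\gamma\in\Gal(\Qb_p/\Q_p)$ be a lift of the geometric Frobenius, so that $b_{\gamma\sigma}\equiv pb_\sigma\bmod n$. We claim that $\varphi\Lambda_\sigma=\Lambda_{\gamma\sigma}$. Indeed, let $K$ be a finite extension of $\Q_p(\mu_n)$ whose Galois group, acting through $\sigma$, stabilizes $\Lambda$. Let $K_0$ be its maximal unramified subfield. The crystalline module of $\HH^m(Y_n,\Qb_p)$ over $K$ is
\[
K_0\otimes_{\Q_p}\HH^m_{\dR}(Y_n/\Q_p)\otimes_{\Q_p}\Qb_p=\bigoplus_{i\bmod[K_0:\Q_p]}\HH^m_{\dR}(Y_n/\Q_p)\otimes_{\Q_p}\Qb_p,
\]
where the $i$-th summand corresponds to the embedding $\gamma^i$ of $K_0$ and computes $\mathrm D_{\gamma^i\sigma}$. The Frobenius sends the $i$-th summand to the next one by $\varphi\otimes1$. The claim follows, since the crystalline module of $\Lambda$ is a Frobenius stable submodule of that of $\R(V_\chi)$.

Let $b$ be as in Proposition~\ref{prop:word}. For large $n$, we have $k\cap\Q(\mu_n)=\Q$. So there is a $\sigma$ extending $\iota$ with $b_\sigma=b$. The embeddings $\gamma^i\sigma$ and $\gamma^i\sigma c$ extend $\iota$ and $\iota c$, and they correspond to $s_i$ and $1-s_i$ in \eqref{eq:compar}. By \eqref{eq:either}, for each $i$, one of $\varphi^i\Lambda_\sigma$ and $\varphi^i\Lambda_{\sigma c}$ lies in $F^0$. This contradicts the choice of $b$.
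\end{proof}

\section{Calculation of the monodromy groups}\label{sec:mono}
We first treat one eigenspace at a time, then all of them together, and finally deduce Theorem~\ref{thm:tate}.

\subsection{The case of a single eigenspace}
\begin{prop}\label{prop:single}
There exists $n_0$ such that, for all primes $n\geq n_0$, all $\ell$ and all $\chi\neq1$, the connected monodromy group of $V_\chi$ is $\GL(V_\chi)$.
\end{prop}
\begin{proof}
Assume first that $\ell=p$. Let $\mathfrak h\subset\mathfrak{sl}(V_\chi)$ be the Lie algebra of the image of the monodromy group in $\PGL(V_\chi)$. The line $\det\mathfrak h$ in the exterior algebra of $\mathfrak{sl}(V_\chi)$ is Galois stable. By Proposition~\ref{prop:noline}, its projection to each nontrivial irreducible summand vanishes. So it is fixed by $\PGL(V_\chi)$, and $\mathfrak h$ is an ideal. If $\mathfrak h$ were zero, every line in $\mathfrak{sl}(V_\chi)$ would be stable under an open subgroup, which is also excluded. Hence $\mathfrak h=\mathfrak{sl}(V_\chi)$. The determinant has infinite order, since its weight is $mr\neq0$. So the group is $\GL(V_\chi)$.

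Now let $\ell$ be arbitrary. Write $\rho_\ell$ for the representation $V_\chi$, and $\rho_p$ for a $p$-adic member of the same compatible system. The characteristic polynomials of Frobenius are Zariski dense among monic polynomials of degree $r$, because this holds for $\rho_p$. So the connected monodromy group $G_\ell$ of $\rho_\ell$ contains a maximal torus of $\GL_r$.

Suppose that $G_\ell$ stabilizes a subspace of dimension $j$, with $0<j<r$. The determinant of this subspace is a de Rham character of an open subgroup. It comes from an algebraic Hecke character, which has a $p$-adic realization $\psi_p$. By compatibility and Chebotarev's theorem, $\psi_p(g)$ is an eigenvalue of $\bigwedge^j\rho_p(g)$ for all $g$ in this subgroup. This property passes to the Zariski closure of the image of $(\rho_p,\psi_p)$, which contains the commutator subgroup $\SL_r\times\{1\}$. But a general element of $\SL_r$ does not have the eigenvalue $1$ on $\bigwedge^j$. So $G_\ell$ is irreducible. A connected irreducible subgroup of $\GL_r$ that contains a maximal torus is $\GL_r$, by the root space argument in the proof of Proposition~\ref{prop:galois}.
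\end{proof}

\subsection{A counting result}
For a prime $n>d$ and $b\in(\Z/n)^\times$, put $u_n(b)=\lfloor d\{b/n\}\rfloor$. This function is not constant.

\begin{lem}\label{lem:count}
\begin{enumerate}
\item If $u_n(ab)=u_n(a'b)$ for all $b$, then $a=a'$ in $(\Z/n)^\times$.
\item If $\sum_{a=1}^{(n-1)/2}m_a\,u_n(ab)$ is independent of $b$, then all $m_a$ are zero.
\end{enumerate}
\end{lem}
\begin{proof}
If $a\neq a'$, choose $b$ with $(a-a')b\equiv(n-1)/2$. Then $\{ab/n\}$ and $\{a'b/n\}$ differ by at least $(n-1)/2n\geq1/d$. So $u_n(ab)\neq u_n(a'b)$.

For the second statement, we have $u_n(b)=d\{b/n\}-\{db/n\}$. For an odd Dirichlet character $\xi$ modulo $n$, this gives
\[
\sum_b\xi(b)^{-1}u_n(ab)=\xi(a)\,\bigl(d-\xi(d)\bigr)\,B_{1,\xi^{-1}}.
\]
The generalized Bernoulli number $B_{1,\xi^{-1}}$ is nonzero, since $L(1,\xi)\neq0$. Hence $\sum_am_a\xi(a)=0$ for all odd $\xi$. The restrictions of the odd characters span the space of functions on $\{1,\dots,(n-1)/2\}$, so all $m_a$ vanish.
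\end{proof}

\subsection{Proof of Theorem~\ref{thm:mono}}
By a theorem of Serre, the field over which the monodromy group of $W$ becomes connected is independent of $\ell$ \cite[Prop.\,6.14]{LP}. We enlarge $k$, keeping it Galois, so that it contains this field. We take $n_0$ as in Proposition~\ref{prop:single}, and larger than $d$ and than the primes ramified in $k$.

Let $\rho$ be a de Rham representation of an open subgroup $\Gal(\Qb/K)$ with values in $Q(\Qb_\ell)$, where $Q$ is $\Gm$ or $\PGL_r$. For each $\sigma\colon\Qb\to\Qb_\ell$, the filtration on $\mathrm D_\sigma$ defines a conjugacy class of cocharacters of $Q$, and hence an element
\[
\deg_\sigma\rho\in\pi_1(Q)=\Z\ \text{ or }\ \Z/r.
\]
It depends only on $\sigma|_K$, and it is unchanged by restriction to open subgroups.

Fix an embedding $\sigma_0$, and write $V_{n,a}$ for the eigenspace of the character $\sigma_0^a$ of $\mu_n(\Qb)$. We may assume that $\Phi_n$ corresponds to $1\leq a\leq(n-1)/2$. Let $\sigma$ run through the embeddings that agree with $\sigma_0$ on $k$, and define $b_n$ by $\sigma_0=\sigma^{b_n}$ on $\mu_n(\Qb)$. Since the primes of $\mathcal N$ are unramified in $k$, the tuple $(b_n)$ runs through the whole of $\prod_{n\in\mathcal N}(\Z/n)^\times$. By \eqref{eq:compar} and Lemma~\ref{lem:w},
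\begin{equation}\label{eq:degree}
\deg_\sigma\det V_{n,a}=w(1)-\theta\,u_n(ab_n).
\end{equation}
The degree of the projective representation on $V_{n,a}$ is the class of this integer modulo $r$. By Lemma~\ref{lem:w}, this class determines $u_n(ab_n)$.

Put $\Gamma=\prod_{n,a}\GL(V_{n,a})$, and let $G\subset G_W\times\Gamma$ be the connected monodromy group of the theorem. We proceed in three steps.

\medskip
\noindent\textbf{Step 1.} \emph{The group $G$ surjects onto $\prod_{n,a}\PGL(V_{n,a})$.} It surjects onto each factor by Proposition~\ref{prop:single}. By Ribet's lemma \cite[\S4.4]{Ribet}, it suffices to treat two factors. If $G$ does not surject onto their product, its image is the graph of an isomorphism $\PGL(V_{n,a})\to\PGL(V_{n',a'})$. After possibly replacing $V_{n',a'}$ by its twisted dual $V_{n',-a'}$, this isomorphism comes from a linear map. Comparing degrees, we get
\[
u_n(ab_n)=u_{n'}(\pm a'b_{n'})\qquad\text{for all }\sigma,
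\]
with a fixed sign. If $n\neq n'$, this is impossible because $u_n$ is not constant. If $n=n'$, Lemma~\ref{lem:count} gives $a=\pm a'$, so the two factors are the same.

\medskip
\noindent\textbf{Step 2.} \emph{The group $G$ surjects onto $\Gamma$.} By Step 1, its image contains $\prod\SL(V_{n,a})$. A nontrivial character of $\Gamma$ has the form $\prod(\det V_{n,a})^{m_{n,a}}$. By \eqref{eq:degree} and Lemma~\ref{lem:count}, its degree is not constant when we vary one suitable $b_n$. So this character is nontrivial on $G$.

\medskip
\noindent\textbf{Step 3.} \emph{We have $G=G_W\times\Gamma$.} Otherwise, by Goursat's lemma, $G_W$ and $\Gamma$ have a nontrivial common quotient $Q$ such that the two maps $G\to Q$ agree. We may assume that $Q=\Gm$ or that $Q=\PGL(V_{n,a})$. As $Q$ is a quotient of $G_W$, the resulting Galois representation extends to a de Rham representation of $\Gal(\Qb/k)$. So its degree depends only on $\sigma|_k$. For $Q=\Gm$, this contradicts what we saw in Step 2. For $Q=\PGL(V_{n,a})$, it contradicts the fact that $u_n$ is not constant. \qed

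\subsection{Proof of Theorem~\ref{thm:tate}}
We apply Theorem~\ref{thm:mono} to $T=Z$ and $\mathcal N=\{n_1,\dots,n_t\}$. Assume that all powers of $Z$ satisfy the Tate conjecture for $\ell$. Then $G_W$ is reductive, and so is $G_W\times\Gamma$. By \eqref{eq:decomp}, an open subgroup of Galois acts on $\HH^*(Y)$ through a Zariski dense subgroup of $G_W\times\Gamma$. Hence $\HH^*(Y)$ is semisimple.

By \eqref{eq:decomp} and the K\"unneth formula, $\HH^*(Y)$ is a direct sum of Tate twists of spaces of the form
\[
\HH^*(Z^j)\otimes\bigotimes_{n\in\mathcal N}\bigotimes_{\chi\in\Phi_n}V_\chi^{\otimes\alpha_\chi}\otimes V_{\chi^{-1}}^{\otimes\beta_\chi},
\]
each embedded by an algebraic correspondence. By the first fundamental theorem of invariant theory for $\GL_r$, the $\Gamma$-invariants of the factor involving the $V_\chi$ are spanned by products of copies of the tensors
\[
\mathrm{id}_\chi\in\End(V_\chi)=V_\chi\otimes V_{\chi^{-1}}(m).
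\]
Since $V_\chi$ is the whole $\chi$-eigenspace of $\HH^*(Y_n)$, the tensor $\mathrm{id}_\chi$ is the class of the projector $\frac1n\sum_{\zeta\in\mu_n}\chi(\zeta)^{-1}\zeta^*$. It is a linear combination of graphs of automorphisms of $Y_n$, so it is algebraic. Taking invariants under $G_W$ as well, we find that every Tate class on $Y$ is a sum of images, under algebraic correspondences, of products of these projectors with Tate classes on powers of $Z$. This proves the second statement.

If $m=2$, then $Z$ is finite and the assumption is trivially satisfied. If $Z$ is a Fermat hypersurface of prime degree, the cohomology of its powers is a sum of lines on which an open subgroup of Galois acts by Jacobi sum characters. It is therefore semisimple. If such a line consists of Tate classes, all its conjugates have Hodge type $(j,j)$. These lines are spanned by algebraic classes, by Shioda's proof of the Hodge conjecture for products of Fermat varieties of the same prime degree \cite{Shioda}. This proves the first statement. \qed

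\begin{thebibliography}{99}

\bibitem{AGV}
V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko.
\newblock {\em Singularities of differentiable maps, Vol.~II}.
\newblock Birkh\"auser, Boston, 1988.

\bibitem{BBH}
F.~Beukers, W.~D. Brownawell, and G.~Heckman.
\newblock Siegel normality.
\newblock {\em Ann. of Math. (2)}, 127:279--308, 1988.

\bibitem{Broughton}
S.~A. Broughton.
\newblock Milnor numbers and the topology of polynomial hypersurfaces.
\newblock {\em Invent. Math.}, 92:217--241, 1988.

\bibitem{Dwork}
B.~Dwork.
\newblock On the Boyarsky principle.
\newblock {\em Amer. J. Math.}, 105:115--156, 1983.

\bibitem{EV}
H.~Esnault and E.~Viehweg.
\newblock {\em Lectures on vanishing theorems}, volume~20 of {\em DMV Seminar}.
\newblock Birkh\"auser, Basel, 1992.

\bibitem{Faltings83}
G.~Faltings.
\newblock Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
\newblock {\em Invent. Math.}, 73:349--366, 1983.

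\bibitem{Faltings89}
G.~Faltings.
\newblock Crystalline cohomology and $p$-adic Galois-representations.
\newblock In {\em Algebraic analysis, geometry, and number theory}, pages 25--80. Johns Hopkins Univ. Press, 1989.

\bibitem{FW}
B.~Ferrero and L.~C. Washington.
\newblock The Iwasawa invariant $\mu_p$ vanishes for abelian number fields.
\newblock {\em Ann. of Math. (2)}, 109:377--395, 1979.

\bibitem{FFK}
A.~Forey, J.~Fres\'an, and E.~Kowalski.
\newblock Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution.
\newblock arXiv:2109.11961.

\bibitem{Kato}
K.~Kato.
\newblock Logarithmic structures of Fontaine--Illusie.
\newblock In {\em Algebraic analysis, geometry, and number theory}, pages 191--224. Johns Hopkins Univ. Press, 1989.

\bibitem{Katz}
N.~M. Katz.
\newblock {\em Convolution and equidistribution}, volume 180 of {\em Annals of Mathematics Studies}.
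\newblock Princeton University Press, 2012.

\bibitem{LP}
M.~Larsen and R.~Pink.
\newblock On $\ell$-independence of algebraic monodromy groups in compatible systems of representations.
\newblock {\em Invent. Math.}, 107:603--636, 1992.

\bibitem{LSaw}
B.~Lawrence and W.~Sawin.
\newblock The Shafarevich conjecture for hypersurfaces in abelian varieties.
\newblock arXiv:2004.09046.

\bibitem{LV}
B.~Lawrence and A.~Venkatesh.
\newblock Diophantine problems and $p$-adic period mappings.
\newblock {\em Invent. Math.}, 221:893--999, 2020.

\bibitem{LS}
F.~Loeser and C.~Sabbah.
\newblock \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes.
\newblock {\em Comment. Math. Helv.}, 66:458--503, 1991.

\bibitem{Moonen}
B.~Moonen.
\newblock On the Tate and Mumford--Tate conjectures in codimension 1 for varieties with $h^{2,0}=1$.
\newblock {\em Duke Math. J.}, 166:739--799, 2017.

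\bibitem{MW}
Mordell--Weil groups over unramified abelian extensions of function fields.
\newblock Preprint, arXiv:2612.22835, 2026.

\bibitem{vdPS}
M.~van~der Put and M.~F. Singer.
\newblock {\em Galois theory of difference equations}, volume 1666 of {\em Lecture Notes in Mathematics}.
\newblock Springer, Berlin, 1997.

\bibitem{Ribet}
K.~A. Ribet.
\newblock Galois action on division points of Abelian varieties with real multiplications.
\newblock {\em Amer. J. Math.}, 98:751--804, 1976.

\bibitem{Serre}
J.-P. Serre.
\newblock {\em Abelian $\ell$-adic representations and elliptic curves}.
\newblock Benjamin, New York, 1968.

\bibitem{Shiho}
A.~Shiho.
\newblock Crystalline fundamental groups II. Log convergent cohomology and rigid cohomology.
\newblock {\em J. Math. Sci. Univ. Tokyo}, 9:1--163, 2002.

\bibitem{Shioda}
T.~Shioda.
\newblock The Hodge conjecture for Fermat varieties.
\newblock {\em Math. Ann.}, 245:175--184, 1979.

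\bibitem{Silverman}
J.~H. Silverman.
\newblock A bound for the Mordell--Weil rank of an elliptic surface after a cyclic base extension.
\newblock {\em J. Algebraic Geom.}, 9:301--308, 2000.

\bibitem{Tate}
J.~Tate.
\newblock Conjectures on algebraic cycles in $\ell$-adic cohomology.
\newblock In {\em Motives (Seattle, 1991)}, volume~55 of {\em Proc. Sympos. Pure Math.}, pages 71--83. Amer. Math. Soc., 1994.

\bibitem{Terasoma}
T.~Terasoma.
\newblock Complete intersections with middle Picard number 1 defined over $\mathbb Q$.
\newblock {\em Math. Z.}, 189:289--296, 1985.

\bibitem{vdW}
B.~L. van~der Waerden.
\newblock Beweis einer Baudetschen Vermutung.
\newblock {\em Nieuw Arch. Wisk.}, 15:212--216, 1927.

\bibitem{Zarhin}
Yu.~G. Zarhin.
\newblock Cyclic covers of the projective line, their jacobians and endomorphisms.
\newblock {\em J. Reine Angew. Math.}, 544:91--110, 2002.

\end{thebibliography}

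\end{document}
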